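# A nonlinear radiation condition and the large-time Dirichlet-to-Neumann map for NLS on the half-line

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the defocusing cubic Schrödinger equation on the half-line with Dirichlet data asymptotic to $ae^{i\omega t}$. For every $a>0$, every $\omega\in\mathbb R$ and decaying initial data of any size, we prove that the Neumann value is asymptotic to $ce^{i\omega t}$. The constant $c=c(a,\omega)$ is explicit and is selected by a nonlinear radiation condition. We also prove a small-data result for the focusing equation.

## 1. Introduction

Consider
$$iq_t+q_{xx}-2|q|^2q=0,\qquad x>0,\ t>0. \tag{1.1}$$
As in [L1], a *solution* is smooth on the closed quarter plane and Schwartz in $x$. We take the Schwartz bounds to be locally uniform in $t$. The Dirichlet problem is globally well posed in $H^2$ [CB]. Write
$$v=e^{-i\omega t}q,\qquad b(t)=v(0,t),\qquad g(t)=v_x(0,t),$$
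and assume that, for some $a>0$,
$$|b-a|+|b'|+|b''|\le C\delta,\qquad \delta(t):=(1+t)^{-2}. \tag{H}$$

The Fokas method needs the unknown Neumann value as well as the Dirichlet datum. For periodic data, the central question is therefore whether the Neumann value is asymptotically periodic, and if so, what its limit is [LF1, L1].

### Previous results

- For *decaying* Dirichlet data, Antonopoulou and Kamvissis proved that the Neumann value decays [AK1].
- For periodic data, Lenells and Fokas verified asymptotic periodicity to low orders of perturbation theory [LF1]. They computed the limit to all orders *assuming* asymptotic periodicity [LF2].
- *Assuming* that $b\to a$ and $g\to c$ at rate $t^{-7/2}$, Lenells [L1] showed that $(a,\omega,c)$ lies in one of five families. He left open which triples occur. The pairs attained exactly for large $t$ are classified in [L2].
- Fromm, Lenells and Quirchmayr [FLQ], following [F], constructed solutions realizing the family with $\omega<-3a^2$. They did so by restricting solutions on the whole line, so the Dirichlet datum is not prescribed.
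- For the focusing equation, the long-time results of [BIK, BKS] assume the asymptotic form of the Neumann value.

The 2026 survey [AK2] still describes the periodic problem as open. To my knowledge, convergence of $g$ for prescribed Dirichlet data and general initial data was not known for any pair $(a,\omega)$.

### The radiation condition

For linear equations, Mao, Mantzavinos and Hoefer [MMH] showed that a radiation condition selects the large-time Dirichlet-to-Neumann map: the emitted wave either decays in $x$ or has nonnegative group velocity. We transfer this idea to (1.1).

A plane wave of (1.1) with amplitude $A$ and wavenumber $K$ has two nonlinear group velocities. These are the characteristic speeds $2(K\pm A)$ of its modulation equations, and we require both to be nonnegative.

**Definition.** A solution of $\Phi''=\omega\Phi+2|\Phi|^2\Phi$ on $[0,\infty)$ is *outgoing* if, as $x\to\infty$, either $(\Phi,\Phi')\to0$, or $|\Phi|\to A>0$ and $\Phi'/\Phi\to iK$ with $K\ge A$.

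By Lemma 4, there is exactly one outgoing $\Phi$ with $\Phi(0)=a$. It is given in the table, where $z=x+x_0$ and $x_0>0$ is fixed by $|\Phi(0)|=a$.

| range | $\Phi$, up to a constant phase | $c=\Phi'(0)$ |
|---|---|---|
| $\omega\le-3a^2$ | $ae^{iKx}$, $K=\sqrt{-\omega-2a^2}$ | $iaK$ |
| $-3a^2<\omega<0$ | $e^{iKx}(K+i/z)$, $K=\sqrt{-\omega/3}$ | $\big(iK^3-(a^2-K^2)^{3/2}\big)/a$ |
| $\omega=0$ | $1/z$ | $-a^2$ |
| $\omega>0$ | $\sqrt\omega/\sinh(\sqrt\omega\,z)$ | $-a\sqrt{\omega+a^2}$ |

For $\omega<0$ we have $A=\min(a,K)$ and $\omega=-K^2-2A^2$. In that case define the rarefaction fan
$$r=K+2A,\qquad u_0(y)=\min\Big\{r,\max\Big\{K,\frac{y+r}3\Big\}\Big\},\qquad s_0=\frac{r-u_0}2 .$$

### New results

**Theorem 1.** Let $a>0$ and $\omega\in\mathbb R$, and let $q$ be any solution of (1.1) satisfying (H).

1. For every $L$, $e^{-i\omega t}q(\cdot,t)\to\Phi$ in $C^1[0,L]$ as $t\to\infty$. In particular,
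$$q_x(0,t)-c\,e^{i\omega t}\longrightarrow0 .$$
2. If $\omega\ne0$, then $g-c\in L^2(0,\infty)$. If $\omega=0$, then $g-c=O(t^{-1/20})$.
3. If $\omega<0$, then
$$\sup_{t\ge1}\int_0^\infty\Big(\big|q_x-iu_0(x/t)q\big|^2+\big(|q|^2-s_0(x/t)^2\big)^2\Big)dx<\infty .$$

**Corollary 2.** Under (H), the only triples from Lenells's list [L1, (2.3a)–(2.3e)] that can occur are (2.3a) with the minus sign, (2.3c), and (2.3d) with the minus sign and $\omega\ge0$.

This follows by comparing that list with the table. The hypotheses differ slightly: (H) involves derivatives of $b$, whereas [L1] imposes a rate on $b$ and $g$ themselves.

For the focusing equation the limit cannot be independent of the initial data, since a stationary soliton and its mirror image have the same Dirichlet value. For small data we have the following.

**Theorem 3.** There is $\epsilon>0$ with the following property. Let $q$ solve $iq_t+q_{xx}+2|q|^2q=0$, with $q(0,t)=ae^{i\omega t}$ for $t\ge t_0$, where $a,\omega>0$. Suppose that
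$$\omega^{-1/2}\|q(t_0)\|_2^2+\omega^{-3/2}\|q_x(t_0)\|_2^2\le\epsilon^2 .$$
Then parts 1 and 2 of Theorem 1 hold with $\Phi=\sqrt\omega\operatorname{sech}(\sqrt\omega(x+x_0))$, $x_0>0$, and $c=-a\sqrt{\omega-a^2}$.

General periodic data, and large data in the focusing case, are not treated here.

### Method

For $\omega<0$, the radiation condition places the fan in $x\ge0$, and the velocity $\operatorname{Im}(\Phi'/\Phi)$ of the outgoing profile is positive and nondecreasing. These signs give a coercive functional whose boundary flux is a negative multiple of $|g-c|^2$. For $\omega\ge0$ we use virial identities centred at $\Phi$. A higher conservation law then turns integral bounds into pointwise convergence.

We adapt several known tools. These are the relative entropy method of Dafermos and DiPerna in its modulated-energy form (Lin–Zhang; Giesselmann–Lattanzio–Tzavaras; Bresch–Gisclon–Lacroix-Violet), smoothed rarefaction waves (Matsumura–Nishihara), bounded virial weights (Kowalczyk–Martel–Muñoz), the pseudoconformal identity (Ginibre–Velo), and a standard Carleman estimate. Everything needed is proved below.

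## 2. Preliminaries

Unmarked integrals are over $x>0$. Constants may depend on the solution, but not on $t$.

**Lemma 4.** The table lists all outgoing profiles with $\Phi(0)=a$.

*Proof.* Substitution shows that the listed functions are outgoing solutions. Conversely, let $\Phi$ be outgoing and put $R=|\Phi|^2$. The quantities $j=\operatorname{Im}(\bar\Phi\Phi')$ and $m=|\Phi'|^2-\omega R-R^2$ are constant, and
$$R'^2=4P(R),\qquad R''=2P'(R),\qquad P(R)=R^3+\omega R^2+mR-j^2 .$$

In the decaying case $j=m=0$. Since $R$ takes arbitrarily small positive values, $\omega\ge0$. Then $R>0$ and $R'=-2R\sqrt{R+\omega}$.

In the other case $j=KA^2$ and $A^2$ is a double root of $P$. Hence
$$P=(R-A^2)^2(R-K^2),\qquad \omega=-K^2-2A^2,\qquad m=2K^2A^2+A^4 .$$
If $K>A$, then $P<0$ on a punctured neighbourhood of $A^2$. So $R\equiv A^2=a^2$ and $\omega<-3a^2$. If $K=A$, then $R\ge K^2$ and $R'=-2(R-K^2)^{3/2}$, so $-3a^2\le\omega<0$.

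These ranges are disjoint. In each of them $R$ and $j$ are determined, and they determine $\Phi$. ∎

### Conservation laws

Put $\rho=|q|^2$, $p=\operatorname{Im}(\bar qq_x)$ and $e=|q_x|^2+\rho^2$. Then
$$\rho_t+2p_x=0,\qquad p_t+S_x=0,\qquad e_t-\big(2\operatorname{Re}\bar q_xq_t\big)_x=0, \tag{2.1}$$
where
$$S=2|q_x|^2+\rho^2-\tfrac12\rho_{xx}=|q_x|^2-\operatorname{Im}(\bar qq_t)-\rho^2 . \tag{2.2}$$

We write Err for any quantity bounded by $C\delta(1+|g|)$. For every $\eta>0$,
$$|\mathrm{Err}|\le\eta|g-c|^2+C_\eta\delta . \tag{2.3}$$
The three fluxes in (2.1), evaluated at $x=0$, are
$$m_0=2a\operatorname{Im}g+\mathrm{Err},\qquad m_1=|g|^2-\omega a^2-a^4+O(\delta),\qquad m_2=-\omega m_0+\mathrm{Err}. \tag{2.4}$$

For the solution $e^{i\omega t}\Phi$, the first two fluxes are constants $m_0^*,m_1^*$. They vanish for $\omega\ge0$, and equal $2KA^2$ and $2K^2A^2+A^4$ for $\omega<0$. The differences $\mu_j=m_j-m_j^*$ satisfy
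$$\mu_0=2a\operatorname{Im}(g-c)+\mathrm{Err},\qquad \mu_1=|g|^2-|c|^2+O(\delta). \tag{2.5}$$
Define
$$N(t)=1+\max_{[0,t]}|g|,\qquad \mathcal D(t)=\int_0^t|g-c|^2dt' .$$
Since $|\mu_0|\le C(|g-c|+\delta)$ and $|\mu_1|\le CN(|g-c|+\delta)$,
$$\int_0^t|\mu_0\mu_1|\,dt'\le CN(1+\mathcal D). \tag{2.6}$$

We need one more conservation law:
$$h=|q_t|^2+2p^2-2\rho^3-\tfrac12\rho_x^2,\qquad h_t+\big(2\operatorname{Im}(\bar q_tq_{xt})+4pS+\rho_t\rho_x\big)_x=0 . \tag{2.7}$$
To check it, differentiate (1.1) in $t$ and use both forms of (2.2):
$$(|q_t|^2)_t+\big(2\operatorname{Im}\bar q_tq_{xt}\big)_x=-4\rho_t\operatorname{Im}(\bar qq_t)=\rho_t(2S+6\rho^2-\rho_{xx}).$$
Then substitute $2S\rho_t=-(4pS)_x-(2p^2)_t$ and $\rho_t\rho_{xx}=(\rho_t\rho_x)_x-\frac12(\rho_x^2)_t$.

At $x=0$, the flux in (2.7) equals
$$\frac d{dt}\,2\operatorname{Im}\big(\overline{(b'+i\omega b)}\,g\big)+\omega^2m_0+2m_0m_1+\mathrm{Err}.$$
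Therefore
$$\int h\,dx=\int_0^t(\omega^2m_0+2m_0m_1)\,dt'+O(N). \tag{2.8}$$

## 3. A convergence criterion

**Lemma 5.** Suppose that $q$ is bounded, that $\mathcal D(\infty)<\infty$, and that $\|q_t(t)\|_{L^2(0,L)}^2\le C_LN(t)$ for every $L$. Then $v(\cdot,t)\to\Phi$ in $C^1[0,L]$ for every $L$. This holds for either sign of the nonlinearity.

*Proof.* The equation gives $\|v\|_{H^2(0,L)}\le C_LN^{1/2}$. Thus $|g|\le CN^{1/2}$, and $N$ is bounded. So $v$ is bounded in $H^2(0,L)$ and $v_t$ is bounded in $L^2(0,L)$.

By the inequality $\|f\|_{C^1}\le C\|f\|_{L^2}^{1/4}\|f\|_{H^2}^{3/4}$, the map $t\mapsto v(\cdot,t)\in C^1[0,L]$ is uniformly continuous. Its range is precompact. In particular $g$ is uniformly continuous, and $g-c\in L^2$ gives $g\to c$.

Let $t_n\to\infty$. Along a subsequence, $v(\cdot,t_n+\cdot)$ converges in $C_{\rm loc}(\mathbb R;C^1[0,L])$, for every $L$, to a solution $v_\infty$. It suffices to show that $w=v_\infty-\Phi$ vanishes.

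Since $w=w_x=0$ at $x=0$, we may extend $w$ by zero to $x<0$. Then $w\in L^\infty_tH^2(-\infty,L)$ and $w_t\in L_t^\infty L^2(-\infty,L)$ for every $L$, and $|iw_t+w_{xx}|\le C|w|$.

Let $y=x-L$ and $\lambda>0$. Conjugating $i\partial_t+\partial_x^2$ by $e^{\lambda y^2/2}$ gives $\mathcal S+\mathcal A$, where
$$\mathcal S=i\partial_t+\partial_x^2+\lambda^2y^2,\qquad \mathcal A=-\lambda(2y\partial_x+1).$$
These are symmetric and antisymmetric, respectively. So for test functions $Z$, with norms in $L^2(\mathbb R^2)$,
$$\|(\mathcal S+\mathcal A)Z\|^2\ge\langle[\mathcal S,\mathcal A]Z,Z\rangle=4\lambda\|Z_x\|^2+4\lambda^3\|yZ\|^2\ge4\lambda^2\|Z\|^2 .$$

By density this applies to $Z=e^{\lambda y^2/2}\chi(x)\operatorname{sech}(t)\,w$, where $\chi$ is smooth, $\chi=1$ for $x\le L$, and $\chi=0$ for $x\ge L+1$. We obtain
$$2\lambda\|Z\|\le C\|Z\|+C_Le^{\lambda/2}.$$
The weight is at least $e^{2\lambda}$ on $x\le L-2$, so letting $\lambda\to\infty$ gives $w=0$ there. Since $L$ is arbitrary, $w=0$. ∎

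## 4. The case $\omega<0$

### 4.1. The smoothed fan

Let $\tau=1+t$ and $\ell=\tau^{1/3}$. Fix $0\le\theta\in C_c^\infty(1,2)$ with integral one, and set
$$u(x,t)=\int u_0\Big(\frac{x-\ell\xi}\tau\Big)\theta(\xi)\,d\xi,\qquad s=\frac{r-u}2,\qquad f=u_t+2(u-s)u_x .$$
Because $K\ge A$, we have $u=K$ and $s=A$ for $x\le\ell$. Also $u=r$ and $s=0$ for $x\ge2r\tau+2\ell$. Moreover $0\le u_x\le1/(3\tau)$, and
$$u_{xx}=\frac1{3\tau\ell}\Big[\theta\Big(\frac{x-2(K-A)\tau}\ell\Big)-\theta\Big(\frac{x-2r\tau}\ell\Big)\Big].$$
Hence, for every polynomial $\alpha$,
$$\|\alpha(u)_{xx}\|_1\le C\tau^{-1},\qquad\|\alpha(u)_{xxx}\|_2\le C\tau^{-3/2}. \tag{4.1}$$

Put $y=(x-\ell\xi)/\tau$. We have $2(u-s)=3u-r$, and $y=3u_0(y)-r$ wherever $u_0'(y)\neq0$. Therefore
$$f=\frac1\tau\int\big[3(u-u_0(y))-\ell'\xi\big]u_0'(y)\theta(\xi)\,d\xi=O(\tau^{-5/3}).$$
The support of $f$ has length $O(\tau)$, so
$$\|f\|_2+\|f\|_4\le C\tau^{-7/6}. \tag{4.2}$$

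Define
$$Dq=q_x-iuq,\qquad E=\int|Dq|^2+(\rho-s^2)^2,\qquad Q=2|Dq|^2+(\rho-s^2)^2 .$$

**Lemma 6.** Let $\alpha,\beta,\gamma,G$ be polynomials in $u$ such that, with $s=(r-u)/2$,
$$\beta'=-(u+s)\alpha',\qquad\gamma'=s^3\alpha',\qquad G'=(2us^3-s^4)\alpha',\qquad\gamma(r)=G(r)=0 .$$
Then $\Lambda=\int\big(\alpha(u)p+\beta(u)\rho+\gamma(u)\big)$ satisfies
$$\frac{d\Lambda}{dt}=\alpha(K)m_1+\beta(K)m_0+G(K)+\int\alpha'(u)u_xQ+O\big(\tau^{-7/6}(1+E)\big).$$

*Proof.* Put
$$Z=p-(u+s)\rho+s^3=\operatorname{Im}(\bar qDq)-s(\rho-s^2).$$
By (2.1),
$$\frac{d\Lambda}{dt}=\alpha(K)m_1+\beta(K)m_0+\int\alpha'(u)\big[u_x\big(S-2(u+s)p\big)+u_tZ\big].$$
Insert $u_t=f-2(u-s)u_x$ and use the algebraic identity
$$S-2(u+s)p-2(u-s)Z=Q-\tfrac12\rho_{xx}+s^4-2us^3 .$$
The last two terms contribute $-\int G(u)_x=G(K)$. By (4.1),
$$\int\alpha(u)_x\rho_{xx}=\int\alpha(u)_{xxx}(\rho-s^2)-\int\alpha(u)_{xx}(s^2)_x=O(\tau^{-3/2}E^{1/2}+\tau^{-2}).$$
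Finally, $|q|\le s+|\rho-s^2|^{1/2}$ gives
$$\int|fZ|\le C\|f\|_2E^{1/2}+\|f\|_4E^{3/4},$$
and (4.2) applies. ∎

Direct differentiation shows that the lemma applies to each row below.

| | $\alpha$ | $\beta$ | $\gamma$ | $G$ |
|---|---|---|---|---|
| $\Lambda_1$ | $2u$ | $2s^2-u^2$ | $-s^4$ | $-2us^4$ |
| $\Lambda_2$ | $4u^3+12us^2$ | $6s^4-3u^4$ | $-6u^2s^4-4s^6$ | $-12us^4(u^2+s^2)$ |

Since $E=\int e-\Lambda_1$, Lemma 6 and (2.4) give
$$E'=-2K\Pi-2\int u_xQ+\mathrm{Err}+O\big(\tau^{-7/6}(1+E)\big), \tag{4.3}$$
where $\Pi=m_1-Km_0-A^4=\mu_1-K\mu_0$.

### 4.2. The boundary layer

Write $R=|\Phi|^2$ and $\Phi'/\Phi=\sigma+iU$, with $\sigma,U$ real. Then $U=KA^2/R$, so
$$U_0:=U(0)>0,\qquad U'\ge0,\qquad K-U=O\big((1+x)^{-2}\big).$$
Define
$$V=\int(K-U)p-(K^2-U^2)\rho,\qquad Q_*=2|q_x-(\sigma+iU)q|^2+(\rho-R)^2 .$$

**Lemma 7.** $\displaystyle V'=K\Pi-U_0|g-c|^2-\int U'Q_*+\mathrm{Err}.$

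*Proof.* The equation for $\Phi$ gives
$$U'=-2\sigma U,\qquad R'=2\sigma R,\qquad \sigma'+\sigma^2=U^2+2R+\omega.$$
Differentiating the last relation, we find
$$[U(\sigma'+2\sigma^2)]'=2U'(\sigma^2+U^2-R).$$
Expanding $Q_*$ gives
$$S-4Up=Q_*-\tfrac12\rho_{xx}+2\sigma\rho_x+2(R-\sigma^2-U^2)\rho-R^2 .$$
Together these relations yield
$$U'(S-4Up)=U'Q_*+\partial_x\big[\sigma U\rho_x-U(\sigma'+2\sigma^2)\rho+KA^2R\big]. \tag{4.4}$$

Compute $V'$ from (2.1), using the fluxes $S-m_1^*$ and $2p-m_0^*$:
$$V'=(K-U_0)\mu_1-(K^2-U_0^2)\mu_0-\int U'\big[(S-m_1^*)-2U(2p-m_0^*)\big].$$
Apply (4.4) to $q$ and to $e^{i\omega t}\Phi$, for which $Q_*=0$, and subtract. There is no contribution from infinity, because $\sigma,\sigma'\to0$. We get
$$V'=K\Pi-U_0\big[\mu_1-U_0\mu_0-2a\sigma(0)\operatorname{Re}(g-c)\big]-\int U'Q_*+\mathrm{Err}.$$
Since $c=a(\sigma(0)+iU_0)$, (2.5) shows that the bracket equals
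$$|g|^2-|c|^2-2\operatorname{Re}\big(\bar c(g-c)\big)+\mathrm{Err}=|g-c|^2+\mathrm{Err}.\qquad∎$$

The term $\Pi$, which need not have a sign, now cancels. By (4.3), Lemma 7 and (2.3),
$$(E+2V)'+U_0|g-c|^2+2\int u_xQ\le C\tau^{-7/6}(1+E).$$
From $|p|\le|q||Dq|+C\rho$ and $\rho\le A^2+|\rho-s^2|$ we obtain
$$|V|\le C\int(1+x)^{-2}(|p|+\rho)\le\tfrac14E+C.$$
Thus $E+2V\ge E/2-C$, and Gronwall's inequality gives
$$\sup_tE+\mathcal D(\infty)+\int_0^\infty\!\!\int u_xQ\,dx\,dt<\infty . \tag{4.5}$$
Returning to (4.3), we also see that $\int_0^t\Pi\,dt'$ is bounded.

Since $\big||q|_x\big|\le|Dq|$, the bound on $E$ controls the $H^1$ norm of $|q|$ on every unit interval. So $q$ is bounded.

For $t\ge1$, the function $u-u_0(x/t)$ is $O(t^{-2/3})$ and is supported in $x\le Ct$. It is therefore bounded in $L^2$. Together with (4.5), this proves parts 2 and 3 of Theorem 1 for $\omega<0$.

### 4.3. Pointwise convergence

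Let $B=u^2+2s^2$. By (2.2), $\operatorname{Im}(\bar qq_t)=\frac12\rho_{xx}-|q_x|^2-2\rho^2$. Hence
$$h=|q_t+iBq|^2-B\rho_{xx}+2B|Dq|^2-\tfrac12\rho_x^2+T(\rho,p),$$
where
$$T(\rho,p)=4Bup-(2Bu^2+B^2)\rho+4B\rho^2+2p^2-2\rho^3 .$$

The first-order Taylor polynomial of $T$ at $(\rho,p)=(s^2,us^2)$ is exactly the integrand of $\Lambda_2$. As $q$ is bounded, the Taylor remainder is $O(Q)$. Since $\rho_x=2\operatorname{Re}(\bar qDq)$, we also have $\rho_x^2=O(Q)$. Finally,
$$\int B\rho_{xx}=-(B\rho_x)|_{x=0}-\int B_x\rho_x=O(N).$$
It follows that
$$\|q_t+iBq\|_2^2\le\int h-\Lambda_2+CN. \tag{4.6}$$

For the polynomials defining $\Lambda_2$, expansion about $(m_0^*,m_1^*)$ with $\omega=-K^2-2A^2$ gives
$$\omega^2m_0+2m_0m_1-\alpha(K)m_1-\beta(K)m_0-G(K)=2\mu_0\mu_1+4K\omega\Pi .$$
Combining (2.8), Lemma 6 and (4.5),
$$\int h-\Lambda_2=\int_0^t(2\mu_0\mu_1+4K\omega\Pi)\,dt'+O(N).$$
This is $O(N)$, by (2.6) and the boundedness of $\int_0^t\Pi\,dt'$. So (4.6) gives $\|q_t\|_{L^2(0,L)}^2\le C_LN$. Lemma 5 completes the proof for $\omega<0$. ∎

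## 5. The case $\omega>0$

### 5.1. A virial identity for $\omega\ge0$

Here $\Phi$ is positive and decreasing. Put
$$w=v-\Phi=w_1+iw_2,\qquad n=\rho-\Phi^2=2\Phi w_1+|w|^2,\qquad F=2\Phi^2|w|^2+n^2 .$$
Regard $F$ as a function of $(\Phi,w,\bar w)$. Then $iw_t+w_{xx}-\omega w=F_{\bar w}$, and
$$\operatorname{Re}(\bar wF_{\bar w})-F=n|w|^2,\qquad F_\Phi=4(\Phi|w|^2+nw_1).$$
The momentum law for $w$ is therefore
$$\big(\operatorname{Im}\bar ww_x\big)_t+\big(2|w_x|^2-\tfrac12(|w|^2)_{xx}+n|w|^2\big)_x=-\Phi'F_\Phi .$$
At $x=0$ we have $w_x=g-c$ and $w,w_{xx}=O(\delta)$. So for the weights $\psi$ used below, $I=\int\psi\operatorname{Im}(\bar ww_x)$ satisfies
$$I'=\psi(0)|g-c|^2+\int\psi'\big(2|w_x|^2-\tfrac12(|w|^2)_{xx}\big)+\int\mathcal P+\mathrm{Err}, \tag{5.1}$$
where
$$\mathcal P=\psi'n|w|^2-4\psi\Phi'(\Phi|w|^2+nw_1).$$

Put $y=-\psi\Phi'/(\psi'\Phi)$, with $\psi'>0$. Completing a square gives a bound valid for $w$ of any size:
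$$\begin{aligned}\mathcal P/\psi'&=\big(|w|^2+(1+2y)\Phi w_1\big)^2+4y\Phi^2|w|^2-(2y-1)^2\Phi^2w_1^2\\&\ge\big(3-4(y-1)^2\big)\Phi^2|w|^2 .\end{aligned} \tag{5.2}$$

### 5.2. Choice of weight

By scaling, assume $\omega=1$, so that $\Phi=1/\sinh z$. Take $\psi=(1-e^{-\kappa z})/\kappa$ with $0<\kappa\le\frac12$. Then
$$y=y_\kappa=\kappa^{-1}(e^{\kappa z}-1)\coth z.$$
Put $Z=e^{-\kappa z/2}w$ and $W_\kappa=4(y_\kappa-1)^2/\sinh^2z$. Integration by parts gives
$$\int\psi'\big(2|w_x|^2-\tfrac12(|w|^2)_{xx}\big)=2\|Z_x\|_2^2+\mathrm{Err}. \tag{5.3}$$
Hence, by (5.1) and (5.2),
$$I'\ge\psi(0)|g-c|^2+2\|Z_x\|_2^2-\int W_\kappa|Z|^2+\mathrm{Err}. \tag{5.4}$$
Here $\psi(0)>0$ denotes the value at $x=0$.

As $\kappa\downarrow0$, $y_\kappa$ decreases to $z\coth z\ge1$, and $zW_{1/2}$ is integrable on $0<z<\infty$. We also have
$$\frac{z(z\coth z-1)^2}{\sinh^2z}=\frac16\Big(\frac{z^3}{\sinh^2z}\Big)''+\frac13\,\frac{z^3}{\sinh^2z},\qquad\int_0^\infty\frac{z^3\,dz}{\sinh^2z}=\frac32\zeta(3).$$
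By dominated convergence,
$$\lim_{\kappa\downarrow0}\int_0^\infty zW_\kappa\,dz=2\zeta(3)-\frac23<2 .$$
Fix $\kappa$ so that this integral is less than $2$. Since $|Z(x)|\le C\delta+z^{1/2}\|Z_x\|_2$, we get
$$\int W_\kappa|Z|^2\le2\|Z_x\|_2^2+C\delta^2.$$
Thus (5.4) becomes $I'\ge\psi(0)|g-c|^2+\mathrm{Err}$.

Let $H=\int(e+\rho)$. By (2.4), $H'=\mathrm{Err}$. Since $\psi$ is bounded, $|I|\le C_0(1+H)$. Therefore
$$\big((C_0+1)H-I\big)'\le-\tfrac12\psi(0)|g-c|^2+C\delta .$$
It follows that $H$ and $\mathcal D$ are bounded.

Consequently $q$ is bounded, and so is $\int_0^tm_0\,dt'=\int\rho(t)-\int\rho(0)$. Also $h\ge|q_t|^2-Ce$ and $m_j=\mu_j$. Now (2.6) and (2.8) give $\|q_t\|_2^2\le CN$. Lemma 5 completes the proof for $\omega>0$. ∎

## 6. The threshold $\omega=0$

Here $v=q$, $\Phi=1/z$ and $x_0=1/a$. The energy $H=\int e$ no longer controls the mass, so we use a pseudoconformal functional. We still have $H'=\mathrm{Err}$. Let $H_*=2a^3/3$ be the energy of $\Phi$.

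**Step 1: the identity.** Take $\psi=z$ in (5.1). Using $2\Phi w_1=n-|w|^2$, we find $\mathcal P=2F-n|w|^2$. Since $\Phi''=2\Phi^3$,
$$H-H_*=\int(|w_x|^2+F)+O(\delta).$$
Hence
$$I'=x_0|g-c|^2+2(H-H_*)-\int n|w|^2+\mathrm{Err}. \tag{6.1}$$

For $t\ge1$ define
$$X=\int\Big(\Big|q_x-\frac{iz}{2t}q\Big|^2+\rho^2\Big)-H_*,\qquad J=\int zp-I=\int\frac{\operatorname{Im}q}z-\operatorname{Im}b .$$
Hölder's inequality gives $|J|\le C(1+\|q\|_4)\le C(1+|X|)$. Set
$$W=t^2X+tJ=t^2(H-H_*)-tI+\tfrac14\int z^2\rho .$$
We have $\frac d{dt}\int z^2\rho=x_0^2m_0+4\int zp$. With (6.1) and $t^2\delta\le1$, this gives
$$W'=-x_0t|g-c|^2+t\int n|w|^2+J+O(1+|g|). \tag{6.2}$$

**Step 2: the nonlinear term.** Write $q=\Phi e^{i\Theta}f$, where $\Theta=(z^2-x_0^2)/(4t)$. Then $f=1+O(\delta)$ at $x=0$, and integration by parts gives
$$X=\int z^{-2}|f_x|^2+z^{-4}(|f|^2-1)^2+O(\delta). \tag{6.3}$$
Expanding $\int z^{-2}\big|f_x-\frac3{2z}(f-1)\big|^2\ge0$ gives Hardy's inequality
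$$\int z^{-2}|f_x|^2\ge\tfrac94\int z^{-4}|f-1|^2-C\delta^2 . \tag{6.4}$$

For every complex number $f$,
$$(|f|^2-1)|f-1|^2\le\tfrac43\Big[(|f|^2-1)^2+\tfrac94|f-1|^2\Big]. \tag{6.5}$$
This is clear for $|f|\le2$. For $|f|>2$, the bound $|f-1|\le|f|+1$ reduces it to $|f|^2-4\le\frac43(|f|-1)^2$, that is, to $(|f|-4)^2\ge0$.

Now $n|w|^2=z^{-4}(|f|^2-1)|f-e^{-i\Theta}|^2$, which is nonpositive where $|f|\le1$. Where $|f|>1$, Young's inequality bounds $z^4n|w|^2$ by
$$(1+\eta)(|f|^2-1)|f-1|^2+\eta(|f|^2-1)^2+C_\eta|1-e^{i\Theta}|^4 .$$
Take $\eta=1/100$, and note that $\int z^{-4}\min(1,z^2/t)^4\le Ct^{-3/2}$. Then (6.3)–(6.5) give
$$\int n|w|^2\le\tfrac{11}8|X|+Ct^{-3/2}. \tag{6.6}$$

**Step 3: decay.** By (6.3), $X\ge|X|-C\delta$. So for $C_1$ large, $Y=W+C_1t$ satisfies $Y\ge(t^2-Ct)|X|$. For all large $t$, we have $Y\ge0$, and (6.2) and (6.6) give
$$Y'+\tfrac12x_0t|g-c|^2\le\big(\tfrac{11}8t+C\big)|X|+C\le\frac{7Y}{5t}+C .$$
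Thus $Y=O(t^{7/5})$ and $\int_1^tt'|g-c|^2dt'=O(t^{7/5})$. Summing over dyadic intervals for the second bound, we obtain
$$X=O(t^{-3/5}),\qquad\mathcal D=O(t^{2/5}).$$
By (6.3), the first estimate implies $\|w\|_{H^1(0,L)}\le C_Lt^{-3/10}$.

The second estimate shows that Err is integrable in time. So $H$ is bounded, and so is $q$, because $\|q\|_\infty^3\le3\|q\|_4^2\|q_x\|_2$. Now (2.6) and (2.8) give $\|q_t\|_2^2\le Ct^{2/5}N$. By the equation,
$$\|w\|_{H^2(0,L)}\le C_Lt^{1/5}N^{1/2}.$$
Interpolating,
$$\|w\|_{C^1[0,L]}^2\le C_L\|w\|_{H^1(0,L)}\|w\|_{H^2(0,L)}\le C_Lt^{-1/10}N^{1/2}.$$
As $g-c=w_x(0,t)$, it follows that $N$ is bounded. Hence $\|w\|_{C^1[0,L]}=O(t^{-1/20})$. This completes the proof of Theorem 1. ∎

## 7. Proof of Theorem 3

By scaling, time translation and phase rotation, assume $\omega=1$ and $t_0=0$. Then $b\equiv a\le\epsilon$, and all Err terms vanish.

The quantity $\|q\|_{H^1}^2-\int\rho^2$ is conserved, and $\int\rho^2\le\|q\|_{H^1}^4$. By continuity, $\|q(t)\|_{H^1}\le2\epsilon$ for all $t$ if $\epsilon$ is small. Also $|\Phi'|\le\Phi\le2\epsilon e^{-x}$. So $w=v-\Phi$ satisfies $\|w\|_\infty\le4\epsilon$.

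Identity (5.1) holds with $\mathcal P$ replaced by $-\mathcal P$. Take $\psi=3-2e^{-x/2}$ and $Z=e^{-x/4}w$. As in (5.3),
$$I'\ge|g-c|^2+2\|Z_x\|_2^2-\int e^{x/2}|Z|^4-C\epsilon^2\int e^{-x/2}|Z|^2,$$
with an absolute constant $C$.

Since $Z(0)=0$, the last integral is at most $4\|Z_x\|_2^2$. For $M=\int e^{x/2}|Z|^4$ we integrate by parts, following Kowalczyk–Martel–Muñoz:
$$M=-2\int e^{x/2}(|Z|^4)_x\le8\|w\|_\infty M^{1/2}\|Z_x\|_2 .$$
So $M\le C\epsilon^2\|Z_x\|_2^2$. For small $\epsilon$ we conclude that $I'\ge|g-c|^2$. Since $I$ is bounded, $\mathcal D(\infty)<\infty$.

In the focusing case $S=2|q_x|^2-\rho^2-\frac12\rho_{xx}$, and the computation proving (2.7) gives
$$\big(|q_t|^2-2p^2-2\rho^3+\tfrac12\rho_x^2\big)_t+\big(2\operatorname{Im}(\bar q_tq_{xt})-4pS-\rho_t\rho_x\big)_x=0 .$$
The boundary fluxes are $m_0=2a\operatorname{Im}(g-c)$ and $m_1=|g|^2-c^2$. So (2.6) holds with $\mu_j=m_j$, and (2.8) holds with the sign of $2m_0m_1$ reversed. As in Section 5.2, $\|q_t\|_2^2\le CN$, and Lemma 5 finishes the proof. ∎
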